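\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\cc{\mathbb C}
\def\rr{\mathbb R}
\def\ff{\mathbb F}
\def\kk{\mathbb K}
\def\pa{\partial}

\title{On pentagonal orbits and perimeters of periodic orbits in complex planar billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ivrii conjectured that the periodic orbits of a smooth Euclidean billiard form a null set. In the plane this is known for periods 3 and 4. Glutsyuk conjectured that a complex analytic planar billiard never has an open set of orbits of odd period. He proved this for period 3, and for algebraic mirrors that avoid the isotropic points at infinity. We prove his conjecture for period 5 with no condition on the mirrors, and we prove Ivrii's conjecture for period 5 in every piecewise $C^\infty$ planar billiard. For an arbitrary number of algebraic mirrors we show that an open family of periodic orbits has even period and zero perimeter in two cases: 1) at most two mirrors contain isotropic points; 2) all mirrors are lines or circles. This gives Ivrii's conjecture for all periods in large explicit classes of real billiards. We obtain parallel results on Plakhov's invisibility conjecture.
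\end{abstract}

\section{Introduction}

Ivrii \cite{I} proved Weyl's two-term asymptotics for the Laplace spectrum of a smooth Euclidean domain under the assumption that {\it the periodic billiard orbits have measure zero}. He conjectured that this assumption always holds. It suffices to consider one period $k$ at a time. The case $k=3$ is settled in \cite{R,S,Vo,Wo,BZ}, and the planar case $k=4$ in \cite{GK}. To our knowledge, no period $k\geq5$ has been settled. The full conjecture is known for special tables, among them convex tables with regular analytic boundary \cite{Va}, generic smooth tables \cite{PS} and very general algebraic planar tables \cite{W2}.

Glutsyuk \cite{G1,G2} introduced a complex version of the planar problem, in which lines in $\cc^2$ reflect from holomorphic curves. Here we solve both the complex and the real planar problem for $k=5$, and we strengthen the result of \cite{G1} on algebraic mirrors. The results are stated in Subsection 1.1, and their counterparts for invisibility in Subsection 1.2.

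\subsection{Complex billiards, main results and plan of the paper}

Equip $\cc^2\subset\mathbb{CP}^2$ with the bilinear form $dx_1^2+dx_2^2$. The points $(1:\pm i:0)$, and the lines through them, are called {\it isotropic}.

\begin{definition}[\cite{G1,G2}]
A {\it complex analytic (algebraic) billiard} is a cyclically ordered list $a_1,\dots,a_k$ of irreducible analytic (algebraic) curves other than isotropic lines. These {\it mirrors} need not be distinct. A {\it periodic orbit} is a polygon with vertices $A_j\in a_j$, $A_j\neq A_{j+1}$, such that the tangent line to $a_j$ at $A_j$ is non-isotropic, and the two edges at $A_j$ differ from it and are symmetric about it. The billiard is {\it $k$-reflective} if every pair in some non-empty open subset of $a_1\times a_2$ extends to a periodic orbit.
\end{definition}

There are 4-reflective billiards, and they are classified in \cite{G2,G3}. Glutsyuk \cite{G1} conjectured that {\it no billiard is $k$-reflective with $k$ odd}. He proved this for $k=3$, and for algebraic billiards in which no mirror contains an isotropic point.

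\begin{theorem}\label{five}
There are no 5-reflective complex analytic planar billiards.
\end{theorem}

The proof applies to formal curves as well, and therefore reaches smooth real billiards.

\begin{theorem}\label{realfive}
In every real planar billiard with piecewise $C^\infty$ boundary, the set of 5-periodic orbits has measure zero.
\end{theorem}

In a two-parameter family of periodic orbits one can choose unit vectors $\mathbf u_j$ along the edges so that the reflection at $A_j$ takes $\mathbf u_{j-1}$ to $\mathbf u_j$. Write $A_{j+1}-A_j=\ell_j\mathbf u_j$. The {\it perimeter} $L=\sum\ell_j$ is defined up to sign and is constant in the family (Lemma \ref{basic}).

\begin{theorem}\label{alg}
Suppose that a $k$-reflective complex algebraic billiard satisfies one of the following conditions:

(a) $a_j$ contains an isotropic point for at most two indices $j$;

(b) every mirror is a line or a circle.

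\noindent Then $k$ is even, and every two-parameter family of periodic orbits has perimeter zero.
\end{theorem}

Real orbits have positive perimeter, so the last assertion excludes even periods too.

\begin{theorem}\label{realalg}
Let $\Omega\subset\rr^n$, $n\geq2$, be a bounded domain with piecewise smooth boundary. Suppose that one of the following conditions holds:

(a) $\pa\Omega$ lies in the zero set of a real polynomial whose top-degree homogeneous part is not divisible by $x_1^2+\dots+x_n^2$;

(b) $n=2$ and $\pa\Omega$ consists of segments and circular arcs.

\noindent Then the set of all periodic orbits in $\Omega$ has measure zero.
\end{theorem}

For $n=2$ and odd periods, case (a) is proved in \cite{G1}.

\begin{remark}
We do not prove Glutsyuk's conjecture in full: for odd $k\geq7$ we obtain only the cases in Theorem \ref{alg}. The Euclidean reflection law is essential in Theorem \ref{five}, since reflective projective billiards exist for every period $k\geq3$ \cite{Go}.
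\end{remark}

In Section 2 we encode a family of orbits as one polygon over a differential field. This replaces analytic continuation of the mirrors. Theorems \ref{alg} and \ref{realalg} are proved in Section 3, and Theorems \ref{five} and \ref{realfive} in Section 4.

We take from \cite{G1} the idea of making an edge isotropic and using the alternation of the two isotropic directions. In a pentagon this sends the three vertices off that edge to an isotropic point, and we find all the ways in which this can happen. We deduce that the mirrors are algebraic, and then get a contradiction from their points at infinity. The reduction to algebraic mirrors, by fixing some mirrors and deforming the others, follows the strategy used for $k=4$ in \cite{G3}, with different tools.

\subsection{Corollaries for invisibility}

Let $B\subset\rr^2$ be a bounded reflecting body with piecewise $C^\infty$ boundary, possibly disconnected. Call an oriented line {\it $k$-invisible}, $k\geq1$, if the ray arriving along it makes exactly $k$ reflections and leaves along the same oriented line. Plakhov \cite[Conjecture 8.2]{P} conjectured that such lines have measure zero. For $k=3,4$ see \cite{P,G1,G3}.

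\begin{corollary}\label{inv5}
For every such body, the 5-invisible lines have measure zero.
\end{corollary}

\begin{corollary}\label{invall}
If $\pa B$ satisfies condition (a) or (b) of Theorem \ref{realalg}, then the $k$-invisible lines have measure zero for every $k$.
\end{corollary}

These follow from Proposition \ref{source} together with Propositions \ref{nopent} and \ref{algpol}, respectively. As usual, real trajectories are assumed to meet the boundary transversally and at smooth points.

\section{Reflective polygons and isotropic edges}

\subsection{Polygons over differential fields}

We use the coordinates $z=x_1+ix_2$, $w=x_1-ix_2$, in which the metric is $dz\,dw$. The slope of a line means $dw/dz$. The symmetry about a line of slope $m$ takes the unit vector $(1/u,u)$ to $(u/m,m/u)$. So two slopes $p,p^*$ are symmetric exactly when $pp^*=m^2$.

A {\it differential field} will be an algebraically closed field $\ff\supset\cc$ with two commuting $\cc$-linear derivations $\pa_1,\pa_2$. Put
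$$df=(\pa_1f,\pa_2f),\qquad df\wedge dg=\pa_1f\,\pa_2g-\pa_2f\,\pa_1g.$$
The field of constants $C=\ker d$ is algebraically closed. If $dx\wedge dy\neq0$, the formula $df=\pa_xf\,dx+\pa_yf\,dy$ defines commuting derivations $\pa_x,\pa_y$. We may use them in place of $\pa_1,\pa_2$ in all the definitions of this subsection. Recall that derivations extend uniquely to algebraic extensions. Recall also the {\it Wronskian criterion}: elements of a field with one derivation are linearly dependent over its constants if and only if their Wronskian vanishes.

\begin{definition}
A {\it reflective $k$-gon} over $\ff$ consists of vertices $A_j=(z_j,w_j)\in\ff^2$, edges $e_j=\{w=p_jz+r_j\}$ through $A_j$ and $A_{j+1}$, and elements $m_j\in\ff^*$, $j\in\mathbb Z/k$, such that
$$dw_j=m_j\,dz_j,\qquad p_{j-1}p_j=m_j^2,\qquad z_j\neq z_{j+1},\qquad dp_j\wedge dr_j\neq0.$$
\end{definition}

The definition is invariant under cyclic shifts, reversal of the order, translations by constants, and the exchange of $z$ and $w$. Differentiating $w_i=p_jz_i+r_j$ gives
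\begin{equation}\label{edge}
dr_j+z_i\,dp_j=(m_i-p_j)\,dz_i,\qquad i=j,\,j+1,
\end{equation}
and hence
\begin{equation}\label{twist}
(z_j-z_{j+1})\,dp_j\wedge dr_j=(m_j-p_j)(m_{j+1}-p_j)\,dz_j\wedge dz_{j+1}.
\end{equation}
Thus $p_j\neq m_j,m_{j+1}$ and $dz_j\wedge dz_{j+1}\neq0$. Set
$$M_j=\{f\in\ff:\ df\wedge dz_j=0\}.$$
This is an algebraically closed field containing $z_j,w_j,m_j$. It is stable under $d/dz_j$, and the constants of this derivation are $C$. By \eqref{edge}, $p_{j-1},p_j\notin M_j$. In particular $p_{j-1}\neq p_j$.

The derivation $\pa_{z_{j+1}}$ of the coordinates $(z_j,z_{j+1})$ kills $M_j$. By the Wronskian criterion, $M_j$ and $M_{j+1}$ are therefore linearly disjoint over $C$.

We say that the $j$-th {\it mirror is algebraic} if $A_j$ lies on an irreducible algebraic curve $a_j$ defined over $C$. The Wronskian criterion, applied to monomials in $z_j,w_j$, shows that this property is neither gained nor lost when $\ff$ is extended.

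The next lemma states two classical facts in this setting: the invariance of the area form (see \cite{W1} for algebraic billiards) and the first variation of length.

\begin{lemma}\label{basic}
There are $u_j\in\ff$, $j\in\mathbb Z/k$, with $u_j^2=p_j$ and $u_{j-1}u_j=m_j$. The element
\begin{equation}\label{omega}
\omega=\frac{dp_j\wedge dr_j}{u_j^3}=(u_{j-1}-u_j)\frac{dp_j}{p_j}\wedge dz_j
\end{equation}
does not depend on $j$. Put $\ell_j=u_j(z_{j+1}-z_j)=(w_{j+1}-w_j)/u_j$ and $L=\sum\ell_j$. Every derivation $\delta$ of $\ff$ satisfies
\begin{equation}\label{var}
2\,\delta L=\sum_j(u_j-u_{j-1})\nu_j,\qquad \nu_j=\frac{\delta w_j}{m_j}-\delta z_j.
\end{equation}
In particular, $L\in C$.
\end{lemma}

\begin{proof}
Choose $u_0$ and define $u_1,\dots,u_k$ recursively. The second equality in \eqref{omega} follows from \eqref{edge}. In the same way,
$$\frac{dp_{j-1}\wedge dr_{j-1}}{u_{j-1}^3}=(u_j-u_{j-1})\frac{dp_{j-1}}{p_{j-1}}\wedge dz_j.$$
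The two expressions agree because $p_{j-1}p_j\in M_j$. Going around the polygon gives $u_k^3=u_0^3$. Since also $u_k^2=u_0^2$, we get $u_k=u_0$.

From $\ell_j^2=(z_{j+1}-z_j)(w_{j+1}-w_j)$ we obtain
$$2\,\delta\ell_j=u_j\,\delta(z_{j+1}-z_j)+u_j^{-1}\delta(w_{j+1}-w_j).$$
Summation gives \eqref{var}. For $\delta=\pa_1,\pa_2$ all the $\nu_j$ vanish.
\end{proof}

\begin{proposition}\label{source}
Each of the following gives a reflective $k$-gon:

(a) a $k$-reflective complex analytic billiard;

(b) a piecewise $C^\infty$ planar billiard whose $k$-periodic orbits have positive measure;

(c) a planar body whose $k$-invisible lines have positive measure.

\noindent The vertices satisfy all polynomial equations of the corresponding mirrors. In cases (b) and (c), $L\neq0$.
\end{proposition}

\begin{proof}
(a) The periodic orbits contain a two-dimensional holomorphic family on which each pair $(A_j,A_{j+1})$ gives local coordinates at a generic point \cite[Subsection 2.2]{G1}. Take for $\ff$ the algebraic closure of the field of meromorphic germs at such a point, and use \eqref{twist}.

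(b), (c) Choose a density point of the set in question, belonging to that set. Let $t_1,t_2$ be coordinates centered there on the space of oriented lines. The successive reflection points and lines of a nearby trajectory are smooth in $t_1,t_2$, and each reflection is a local diffeomorphism of the space of lines.

A smooth function that vanishes on a set with density point $0$ has zero Taylor series at $0$. Indeed, otherwise its lowest homogeneous term would keep it from vanishing in a small sector. So the line obtained after $k$ reflections has the same Taylor series as the initial line. In case (c) we also have $A_k\neq A_1$, since the invisible line enters the body at $A_1$ and leaves it at $A_k$. Hence the Taylor series form a reflective $k$-gon over the algebraic closure of the fraction field of $\cc[[t_1,t_2]]$.

We can take $u_j=e^{-i\varphi_j}$, where $\varphi_j$ is the direction angle of the $j$-th oriented line. In case (b), the constant term of $L$ is then the length of the orbit. In case (c), it is $\sum_{j<k}|A_jA_{j+1}|\pm|A_1A_k|$, which is positive by the strict triangle inequality.
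\end{proof}

\begin{definition}
A subfield $F\subset\ff$ is {\it closed} if it is algebraically closed, contains $C$ and a pair $x,y$ with $dx\wedge dy\neq0$, and is stable under $\pa_x,\pa_y$.
\end{definition}

By the chain rule, the choice of $x,y\in F$ does not matter. For example, the algebraic closure $\overline{M_jM_{j+1}}$ of the compositum is closed. We say that $F$ contains a vertex or an edge if it contains $(z_j,w_j)$ or $(p_j,r_j)$, respectively.

\begin{lemma}\label{closed}
Let $F$ be a closed subfield.

(a) If $F$ contains $A_j$ and one edge at $A_j$, then it contains the other edge.

(b) If $F$ contains both edges at $A_j$, then it contains $A_j$.

(c) If $F$ contains one edge at $A_j$ and the $j$-th mirror is algebraic, then $F$ contains $A_j$.
\end{lemma}

\begin{proof}
In (a) we have $m_j=dw_j/dz_j\in F$. In (b) the edges have different slopes. In (c), let $Q=0$ be the equation of the mirror and $(p,r)$ the edge. Then $z_j$ is a root of $Q(z,pz+r)$. This polynomial in $z$ is non-zero, since $p,r$ are algebraically independent over $C$.
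\end{proof}

\subsection{Reflection of an almost isotropic edge}

Let $E$ be an algebraically closed field with a derivation $f\mapsto f'$ and constants $C\supset\cc$. The field of Puiseux series
$$\kk=\bigcup_{n\geq1}E((h^{1/n}))$$
is algebraically closed. We make it a differential field by letting $\pa_1$ differentiate the coefficients and putting $\pa_2=h\,\pa/\pa h$. Its constants are $C$. Let $v$ denote the order in $h$. Neither derivation decreases $v$, so $v(df\wedge dg)\geq v(f)+v(g)$.

We write $f\to\infty$ if $v(f)<0$. Otherwise we write $f\to\bar f$, where $\bar f\in E$ is the coefficient of $h^0$. We write $f\sim g$ if $f/g\to1$, and $f\asymp g$ if $f/g$ tends to an element of $C^*$. The relation $\asymp$ does not depend on the choice of roots in rational powers.

\begin{lemma}\label{series}
Let $t\in\kk^*$, $v(t)\neq0$ and $df\wedge dt=0$. Then $f$ is a Laurent series with coefficients in $C$ in an element $\tau$ such that $v(\tau)>0$ and $t$ is an integer power of $\tau$.
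\end{lemma}

\begin{proof}
Let $t,f\in E((h^{1/n}))$. This field contains $\tau$ with $v(\tau)=1/n$ and $\tau^{nv(t)}=t$. Expand $f=\sum c_i\tau^i$ with $c_i\in E$. Then $0=df\wedge d\tau=(\sum c_i'\tau^i)\,\pa_2\tau$, so every $c_i'$ vanishes.
\end{proof}

Consider a reflective polygon over $\kk$. A vertex is {\it free} if both its coordinates have limits in $E\setminus C$. An edge is {\it horizontal} if $v(p)=1$ and $r$ has a limit in $E\setminus C$. It is {\it vertical} if it becomes horizontal when $z$ and $w$ are exchanged. For a horizontal edge, $dp\wedge dr\sim-p\,\bar r\,'$. So if there is a horizontal edge, then
\begin{equation}\label{vomega}
v(\omega)=-\tfrac12.
\end{equation}

\begin{lemma}\label{one}
Let $(p,r)$ and $(p^*,r^*)$ be the two edges at a vertex $(z,w)$, and let the first be horizontal. Then the vertex has one of the following types.

{\rm(F)} It is free, and the second edge is vertical.

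{\rm(P)} We have $z\to\infty$ and $w\asymp z^\alpha$ with rational $0<\alpha<1$. Moreover,
$$p\sim w/z,\qquad p^*\sim\alpha^2p,\qquad r^*\asymp w\to\infty.$$

{\rm(H)} We have $z\to\infty$ and $w-c\asymp z^{-s}$ with $c\in C$ and rational $s>0$. Moreover, $v(p^*)=1+2s$, $v(r^*-c)=s$ and
\begin{equation}\label{H}
\bar r-c\asymp(r^*-c)^{2+1/s}/p^*.
\end{equation}

\noindent For types {\rm(P)} and {\rm(H)}, $v(p^*)\geq1$ and the second edge is neither horizontal nor vertical. For these two types, the mirror contains an isotropic point if it is algebraic.
\end{lemma}

\begin{proof}
Suppose $v(z)\geq0$. Then $w\to\bar r\notin C$. If $\bar z$ were in $C$, Lemma \ref{series} with $t=z-\bar z$ would give $\bar w\in C$. So the vertex is free, and $m\to\bar w'/\bar z'\neq0$. Hence $v(p^*)=-1$ and $-r^*/p^*=z-w/p^*\to\bar z$. This is type (F).

Suppose $z\to\infty$. By Lemma \ref{series}, either $w\asymp z^\alpha$ with $\alpha>0$, or $w-c\asymp z^{-s}$ with $c\in C$ and $s>0$.

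In the first case $pz=w-r\sim w$, which forces $\alpha<1$. Also $m\sim\alpha w/z\sim\alpha p$. Hence $p^*\sim\alpha^2p$ and $r^*=w-p^*z\sim(1-\alpha^2)w$.

In the second case $pz\to c-\bar r\neq0$, so $v(z)=-1$. Since $m\asymp z^{-s-1}$, we get $p^*=m^2/p\asymp z^{-2s-1}/(\bar r-c)$. Thus $v(p^*z)=2s>s$, and $r^*-c\sim w-c\asymp z^{-s}$. This gives \eqref{H}.

In both cases $z\to\infty$ and $w/z\to0$, so the vertex tends to an isotropic point.
\end{proof}

\section{Algebraic billiards: proofs of Theorems \ref{alg} and \ref{realalg}}

Theorem \ref{alg}, the planar case of Theorem \ref{realalg} and Corollary \ref{invall} follow from Proposition \ref{source} and the next statement. A {\it circle} is a curve $(z-z_0)(w-w_0)=R^2$ with $R\neq0$.

\begin{proposition}\label{algpol}
Let a reflective $k$-gon have algebraic mirrors satisfying condition (a) or (b) of Theorem \ref{alg}. Then $k$ is even and $L=0$.
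\end{proposition}

\begin{proof}
In case (a), number the mirrors so that at most one of $a_2,\dots,a_k$ contains an isotropic point. In both cases, Lemma \ref{closed} shows that the polygon lies in the closed field $\overline{C(z_1,p_1)}$. Take $E=\overline{C(x)}$ with $x'=1$, and embed the closed field in $\kk$ by $z_1\mapsto x$, $p_1\mapsto h$. Then $A_1$ is free, $e_1$ is horizontal and $e_k$ is vertical.

(a) Choose $i\in\{2,\dots,k\}$ so that the mirrors other than $a_1,a_i$ contain no isotropic point. Move from $A_1$ to $A_i$ along both sides of the polygon. At each step apply Lemma \ref{one}, exchanging $z$ and $w$ when the edge is vertical. Every intermediate vertex is free, and every edge is horizontal or vertical. By the same lemma $A_i$ is free too.

So horizontal and vertical edges alternate, and $k$ is even. The two formulas for $\ell_j$ in Lemma \ref{basic} give $v(\ell_j)\geq\frac12$ for both kinds of edges. The constant $L$ thus has positive order, and hence is zero.

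(b) We show by induction that $A_j$ and $e_j$ are defined over $E((h))$ and that $v(p_j)\equiv(-1)^{j-1}\pmod4$. This holds for $j=1$. The step is immediate if $a_{j+1}$ is a line.

If $a_{j+1}$ is a circle, translate its center to the origin. This does not change $\omega$. Then $p_jz_{j+1}^2+r_jz_{j+1}=R^2$. By \eqref{omega} and \eqref{vomega}, $-\frac12\geq v(r_j)-\frac12v(p_j)$, so $v(p_j/r_j^2)>0$. The discriminant $r_j^2(1+4R^2p_j/r_j^2)$ is therefore a square in $E((h))$, and $z_{j+1}\in E((h))$. The formula $p_{j+1}=R^4/(z_{j+1}^4p_j)$ completes the step.

Since $p_{k+1}=p_1$, the number $k$ is even. Every $v(p_j)$ is odd, so every $\ell_j$ lies in $h^{1/2}E((h))$. The only constant in this set is $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realalg} for $n\geq3$]
Let $P$ be the polynomial, which we may take square-free, and let $q=\sum x_i^2$. Orbits through singular points of $\{P=0\}$ have measure zero. Near any other orbit the billiard map is analytic. So if the theorem fails, there is an open set of $k$-periodic orbits for some $k$. On it the perimeter is a positive constant, by the first variation formula. The vertices and edge lengths generate a finite extension $K$ of the field of rational functions of the first edge.

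Let $\Gamma=\{q=0\}\subset\mathbb{CP}^{n-1}$. The complex affine lines with direction in $\Gamma$ form an irreducible hypersurface $\Delta$, of dimension $2n-3$, in the space of lines. Extend the order of vanishing along $\Delta$ to a valuation of $K$. Call an edge {\it good} if its reduction is a generic point of $\Delta$, that is, a point lying in no proper subvariety defined over $\cc$. The first edge is good.

Let a good edge with direction $\mathbf u$ end at a vertex $A$, which lies on an irreducible component $S$ of $\{P=0\}$. The top-degree part of $P$ does not vanish identically on $\Gamma$, so $A$ has a finite reduction $\bar A$. The pair $(\bar A,\bar{\mathbf u})\in S\times\Gamma$ determines the reduced edge, and $\dim(S\times\Gamma)=\dim\Delta$. Hence this pair is generic in $S\times\Gamma$, and the map $S\times\Gamma\to\Delta$ is dominant.

Since $S$ has real points with $\nabla P\neq0$, the function $q(\nabla P)$ does not vanish identically on $S$. So reflection is a birational involution of $S\times\Gamma$, and the next edge is good.

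Thus all edges are good and all vertices have finite reductions. Each squared length $q(A_{j+1}-A_j)$ reduces to $0$. So the perimeter reduces to $0$, which is a contradiction.
\end{proof}

\section{Pentagonal orbits: proofs of Theorems \ref{five} and \ref{realfive}}

By Proposition \ref{source}, both theorems and Corollary \ref{inv5} follow from the next statement.

\begin{proposition}\label{nopent}
There is no reflective pentagon over any differential field.
\end{proposition}

\subsection{Degenerate pentagons}

A reflective pentagon over $\kk$ is {\it degenerate} if
$$z_1=x,\qquad z_2=x+h,\qquad w_1\to f_1,\qquad w_2\to f_2,$$
where $x\in E$, $x'=1$, and $f_1\neq f_2$ are non-constant elements of $E$. Then $A_1,A_2$ are free and $e_1$ is vertical. The edges $e_2,e_5$ are horizontal, with $r_2\to f_2$ and $r_5\to f_1$.

Put $N=\overline{C(x)}$. A {\it branch} of an algebraic mirror $\{Q(z,w)=0\}$ is a root $f\in N$ of $Q(x,f)=0$.

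\begin{lemma}\label{spec}
Let a reflective pentagon over $\ff$ be given.

(a) Suppose that it lies in $\overline{M_1M_2}$ and that one of the first two mirrors is not algebraic. Then there is a degenerate pentagon, over some $E$ with constants $C_E$, in which $f_1$ or $f_2$ is transcendental over $C_E(x)$.

(b) Suppose that all the mirrors are algebraic, and let $f_1\neq f_2$ be branches of $a_1$ and $a_2$. Then there is a degenerate pentagon with $E=N$, the same mirrors and these $f_1,f_2$.
\end{lemma}

\begin{proof}
For $i=1,2$, put $K_i=M_i$ in case (a) and $K_i=\overline{C(z_i)}$ in case (b). The pentagon lies in $\overline{K_1K_2}$; in case (b) this follows from Lemma \ref{closed}. Identify $\overline{C(z_i)}\subset K_i$ with $N$ so that $z_i$ becomes $x$. In case (b), do this so that $w_i$ becomes $f_i$.

The ring $K_1\otimes_NK_2$ is a domain because $N$ is algebraically closed. The derivations $d/dz_i$ induce a derivation on it. Let $E$ be the algebraic closure of its fraction field, let $\iota_i:K_i\to E$ be the natural embeddings, and put $f_i=\iota_iw_i$. In case (a) one of the $w_i$ is not in $N$, so $f_1\neq f_2$. The corresponding $f_i$ is transcendental over $C_E(x)$ by the Wronskian criterion.

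Map $K_1$ to $\kk$ by $\iota_1$, and map $K_2$ to $\kk$ by $g\mapsto\sum_n(\iota_2g)^{(n)}h^n/n!$. By the Wronskian criterion for $\pa/\pa h$, elements of $K_2$ that are linearly independent over $C$ have images that are linearly independent over $E$. So $K_1\otimes_CK_2\to\kk$ is injective. As $K_1,K_2$ are linearly disjoint over $C$, this map extends to an embedding $\overline{K_1K_2}\to\kk$. It carries $\pa_{z_1},\pa_{z_2}$ to $\pa_1-\pa/\pa h$ and $\pa/\pa h$, which are the partial derivatives in the coordinates $(x,x+h)$. The image is the required pentagon.
\end{proof}

\begin{lemma}\label{three}
In a degenerate pentagon $z_3,z_4,z_5\to\infty$, and one of the following holds.

(i) The vertices $A_3,A_5$ have type {\rm(P)}, and $f_2=\lambda f_1+\mu$ with $\lambda\in C^*$, $\mu\in C$.

(ii) There are $c\in C$ and rational $s_j>0$ with $w_j-c\asymp z_j^{-s_j}$ for $j=3,4,5$. Moreover, $f_2-c\asymp(f_1-c)^\sigma$ for a positive rational $\sigma\neq1$. If $\sigma>1$, then $s_5>s_4$.

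(iii) There is $c\in C$ with $w_3,w_4,w_5\to c$. Moreover, there are a rational $b\in(0,1)$ and $\xi_1,\xi_2\in E$ such that
$$\xi_1\xi_2=b^2,\qquad f_i-c\asymp(1-\xi_i)^{1+1/b}/\xi_i,\quad i=1,2.$$
\end{lemma}

\begin{proof}
Suppose that $A_3$ is free, so that $e_3$ is vertical. Apply Lemma \ref{one} at $A_4$ with $z,w$ exchanged: either $e_4$ is horizontal, or it is not vertical and $v(p_4)<0$. Apply it at $A_5$: either $e_4$ is vertical, or it is not horizontal and $v(p_4)>0$. These conclusions are incompatible. Hence $A_3$ has type (P) or (H), and by symmetry so does $A_5$. In particular $v(p_3),v(p_4)\geq1$.

Formulas \eqref{omega} and \eqref{vomega} at $A_4$ give
\begin{equation}\label{z4}
v(z_4)\leq-\tfrac12\bigl(1+\min(v(p_3),v(p_4))\bigr)<0.
\end{equation}
By Lemma \ref{series}, $w_4=c+W$ with $c\in C$ and $W\asymp z_4^\beta$ for a rational $\beta\neq0$. Thus $v(W)\neq0$ and $m_4\sim\beta W/z_4$. Put $\xi=p_3z_4/W$ and $\eta=p_4z_4/W$. Then
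\begin{equation}\label{xi}
\xi\eta\to\beta^2,\qquad r_3-c=W(1-\xi),\qquad r_4-c=W(1-\eta),
\end{equation}
and $v(\xi)=-v(\eta)=\frac12(v(p_3)-v(p_4))$.

\medskip
{\bf Case 1:} $v(p_3)\neq v(p_4)$. First let $v(p_3)<v(p_4)$. Then $A_5$ has type (H), with some exponent $s_5$, and $r_4-c\sim W$. As $r_4$ has a finite limit, $W\to0$. Hence $w_5\to c$, $v(W)=s_5$, and $s_4=-\beta$ is positive. Next,
$$r_3-c\sim-W\xi=-p_3z_4,\qquad v(r_3-c)=s_5+v(\xi)=\tfrac12(v(p_3)-1)\geq0.$$
So $A_3$ has type (H), with some exponent $s_3$, and $v(r_3-c)=s_3>0$. Therefore $w_3\to c$ and $v(z_4)=-1-s_3$. This gives
$$s_5=s_4(1+s_3)>s_4.$$
Now use \eqref{H} at $A_3$ and $A_5$, together with $r_4-c\asymp z_4^{-s_4}$ and $p_3p_4\asymp z_4^{-2s_4-2}$. We get
$$f_2-c\asymp p_3^{1+1/s_3}z_4^{2+1/s_3},\qquad f_1-c\asymp p_3\,z_4^{2-s_4/s_5}=p_3\,z_4^{(1+2s_3)/(1+s_3)}.$$
This is (ii) with $\sigma=1+1/s_3$. If $v(p_3)>v(p_4)$, the symmetric argument gives (ii) with $\sigma=(1+1/s_5)^{-1}<1$.

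\medskip
{\bf Case 2:} $v(p_3)=v(p_4)=1$. Both $A_3$ and $A_5$ have type (P). At $A_3$ we have $r_3\to\infty$ and $p_3\asymp r_3^{1-1/\alpha}$. If $\bar\xi\notin C$, then by \eqref{xi} this reads
$$\bar\xi\,z_4^{\beta-1}\asymp\bigl(z_4^\beta(1-\bar\xi)\bigr)^{1-1/\alpha}.$$
Comparing orders shows that the powers of $z_4$ cancel. So $\bar\xi(1-\bar\xi)^{1/\alpha-1}\in C$, and $\bar\xi$ is algebraic over $C$, a contradiction.

Hence $\bar\xi,\bar\eta\in C^*$, and $p_2\asymp p_3\asymp p_4\asymp p_5$. But $p_2/p_5=(m_2/m_1)^2\to(f_2'/f_1')^2$. So $f_2'/f_1'$ is constant, which is (i).

\medskip
{\bf Case 3:} $v(p_3)=v(p_4)=1+2s$ with $s>0$. Both $A_3$ and $A_5$ have type (H) with exponent $s$. We have
$$\beta\,v(z_4)=v(W)=1+2s+v(z_4),$$
and $v(z_4)\leq-1-s$ by \eqref{z4}. Hence $|\beta|<1$. So one of $\bar\xi,\bar\eta$ differs from $1$, say $\bar\xi$. Then $v(r_3-c)=v(W)$, and $W\to0$ because $r_3$ has a finite limit. By \eqref{xi}, $r_3,r_4\to c$, and so $w_3,w_5\to c$. It follows that $v(W)=s$, $\bar\eta\neq1$ and $v(z_4)=-1-s$.

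Put $b=-\beta=s/(1+s)$, so that $1+1/b=2+1/s$. Then $p_3=\xi W/z_4\asymp\bar\xi\,W^{1+1/b}$, and similarly $p_4\asymp\bar\eta\,W^{1+1/b}$. Substitution in \eqref{H} gives (iii) with $\xi_2=\bar\xi$ and $\xi_1=\bar\eta$.
\end{proof}

\subsection{Algebraicity of the mirrors}

For $\nu_j\in M_j$ we write $H_j=(u_j-u_{j-1})\nu_j$. Note that $H_j=0$ only if $\nu_j=0$.

\begin{lemma}\label{deform}
Let a closed subfield $F$ contain the vertices $A_1,\dots,A_n$ of a reflective pentagon, where $n\geq2$, but not all five vertices. Then, after extending $\ff$, there are $\nu_j\in M_j$, $n<j\leq5$, not all zero, with $\sum_{j>n}H_j=0$.
\end{lemma}

\begin{proof}
Use the derivations $\pa_{z_1},\pa_{z_2}$, which preserve $F$. Let $A_i$ be the first vertex outside $F$. Then $F$ contains $e_{i-1}$, so $z_i$ is transcendental over $F$. Choose a derivation $\delta$ of $\ff$ that kills $F$ and has $\delta z_i=1$.

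Embed $\ff$ in $\ff[[t_1,t_2]]$ by the Taylor map
$$f\mapsto\sum_{a,b\geq0}(\pa_{z_1}^a\pa_{z_2}^bf)\,\frac{t_1^at_2^b}{a!\,b!}.$$
The algebraic closure of the fraction field, with the derivations $\pa/\pa t_1,\pa/\pa t_2$, is an extension of the differential field $\ff$. Let $\delta$ act on the coefficients of series, and extend it to this field. It commutes with $d$. It kills the image of $F$ and does not kill the image of $z_i$.

In the extension, define $\nu_j$ by \eqref{var}. Then
$$d(m_j\nu_j)=d(\delta w_j-m_j\,\delta z_j)=(\delta m_j)\,dz_j-(\delta z_j)\,dm_j,$$
so $\nu_j\in M_j$. We have $\nu_j=0$ for $j\leq n$, while $\nu_i=(p_{i-1}/m_i-1)\,\delta z_i\neq0$. Finally $L\in C\subset F$, so $\delta L=0$, and \eqref{var} is the required relation.
\end{proof}

We shall use the following observation twice. {\it If the tangent line at $A_j$ passes through a constant point of the projective plane, then the $j$-th mirror is a line.} Indeed, let $b_0w_j-b_2=m_j(b_0z_j-b_1)$ with constants $b_i$ not all zero. Then $b_0z_j-b_1\neq0$, and differentiation gives $dm_j=0$.

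The relation that appears in the next proof is a form of the Joachimsthal integral, which characterizes conics; compare \cite{AT}.

\begin{lemma}\label{two}
A closed subfield containing three consecutive vertices of a reflective pentagon contains all five.
\end{lemma}

\begin{proof}
Suppose that $F$ contains $A_1,A_2,A_3$ but not all the vertices. By Lemma \ref{closed}, neither the fourth nor the fifth mirror is algebraic. Lemma \ref{deform} gives $H_4+H_5=0$ in an extension, whose constants we again denote by $C$. Multiplying by $u_4$, we get
$$\nu_4(p_4-m_4)=\nu_5(p_4-m_5),\qquad \nu_4\nu_5\neq0.$$
Let $X_j$ be the column $(1,z_j,w_j)^T$. Let $\Lambda_j$ be the row of coefficients of the affine function $\nu_j(w-w_j-m_j(z-z_j))$, which defines the tangent line at $A_j$. Both have entries in $M_j$. After multiplication by $z_5-z_4$, the relation becomes
$$\Lambda_4X_5=-\Lambda_5X_4.$$

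By linear disjointness, this is an identity in $M_4\otimes_CM_5$. The entries of $X_5$ are linearly independent over $C$. Apply $C$-linear functionals $M_5\to C$ dual to these entries. We obtain $\Lambda_4=X_4^TB$ for a constant $3\times3$ matrix $B$.

Now $X_4^TBX_4=\Lambda_4X_4=0$. Since the fourth mirror is not algebraic, $B$ is skew-symmetric. So $B$ has a non-zero constant kernel vector, and $\Lambda_4$ vanishes on it. By the observation above the fourth mirror is a line, a contradiction.
\end{proof}

\begin{lemma}\label{recover}
If a closed subfield $F$ contains $e_{j-1}$ and some $H_j\neq0$, then it contains $A_j$.
\end{lemma}

\begin{proof}
Use the coordinates $(p,r)=(p_{j-1},r_{j-1})$, and drop the index $j$ from $z,w,m,\nu$. The element $G=-u_{j-1}H_j=\nu(p-m)$ lies in $F$. By \eqref{edge}, the derivation $\pa_p-z\pa_r$ kills $z$, and hence kills $M_j$. Applying it twice to $G$ gives
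$$G_{pp}-2zG_{pr}+z^2G_{rr}=0.$$
Suppose $z\notin F$. Then the three coefficients vanish, so $G=b_1p+b_0r-b_2$ with constants $b_i$ not all zero. Substitute $r=w-pz$ and use $p\notin M_j$. We get $\nu=b_1-b_0z$ and $-\nu m=b_0w-b_2$. By the observation above the mirror is a line. Then $z\in F$ by Lemma \ref{closed}(c), a contradiction.
\end{proof}

\begin{lemma}\label{pair}
If a reflective pentagon lies in $\overline{M_jM_{j+1}}$, then its $j$-th and $(j+1)$-th mirrors are algebraic.
\end{lemma}

\begin{proof}
Let $j=1$. By Lemma \ref{spec}(a), it suffices to show that in every degenerate pentagon $f_1$ and $f_2$ are algebraic over $C(x)$. Here $C$ denotes the constants of $E$.

Write $(p,r)=(p_2,r_2)$. Let $\mathcal D$ be the set of derivations $\delta$ of $\kk$ that kill $C,p,r$ and for which $v(\delta f)-v(f)$ is bounded below. It is stable under commutators with $\pa_p$ and $\pa_r$. So the common kernel $F$ of all $\delta\in\mathcal D$ is a closed subfield, and it contains $e_2$.

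Since $z_3\to\infty$, Lemma \ref{series} expresses $w_3$ as a series in a root of $1/z_3$ with constant coefficients. Each $\delta\in\mathcal D$ may be applied to it term by term, so $\delta w_3=m_3\,\delta z_3$. The equation of $e_2$ gives $\delta w_3=p_2\,\delta z_3$. As $m_3\neq p_2$, the field $F$ contains $A_3$, and hence $e_3$. The same argument applies to $A_4$ and then to $A_5$, because $z_4,z_5\to\infty$. By Lemma \ref{two}, $F$ contains $A_1$ and $A_2$ as well.

Let $\delta_0$ be any derivation of $E$ that kills $C(f_2)$. Let it act on $\kk$ through the coefficients. Then
$$\delta=\delta_0-(\delta_0p)\,\pa_p-(\delta_0r)\,\pa_r$$
belongs to $\mathcal D$. We have $v(\delta_0p)\geq1$, $v(\delta_0r)>0$ and $v(dp\wedge dr)=1$. If $v(f)\geq0$, then $v(df\wedge dr)>0$ and $v(dp\wedge df)\geq1$. This means $v(\pa_pf)>-1$ and $v(\pa_rf)\geq0$, and so $\delta f\to\delta_0\bar f$.

Taking $f=z_1$ and $f=w_1$, we get $\delta_0x=\delta_0f_1=0$. As $\delta_0$ was arbitrary, $x$ and $f_1$ are algebraic over $C(f_2)$. Since $x\notin C$, both $f_1$ and $f_2$ are algebraic over $C(x)$.
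\end{proof}

\begin{proposition}\label{allalg}
All the mirrors of a reflective pentagon are algebraic.
\end{proposition}

\begin{proof}
By Lemma \ref{pair} and cyclic symmetry, it suffices to show that $F=\overline{M_1M_2}$ contains the pentagon. Suppose it does not. Lemma \ref{deform} gives a non-trivial relation $H_3+H_4+H_5=0$ in an extension. At least two terms are non-zero. Reversing the order if necessary, we may assume $H_5\neq0$.

In the extension, the closed field $\overline{M_3M_4}$ contains $e_2,e_3,e_4$, hence $H_3$ and $H_4$, and hence $H_5$. It contains $A_5$ by Lemma \ref{recover}, and then the whole pentagon by Lemma \ref{two}. By Lemma \ref{pair}, the third and fourth mirrors are algebraic. But then Lemma \ref{closed} shows that $F$ contains the pentagon, a contradiction.
\end{proof}

\subsection{Algebraic mirrors: end of the proof}

\begin{proof}[Proof of Proposition \ref{nopent}]
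Suppose that a reflective pentagon exists. By Proposition \ref{allalg}, its mirrors $a_j$ are algebraic curves over $C$. Let $\hat a_j$ be their smooth projective models. The coordinates $z,w$ are non-constant rational functions on each $\hat a_j$.

Any pair $(P,Q)\in\hat a_1\times\hat a_2$ with $z(P)=z(Q)\in C\cup\{\infty\}$ lies on an irreducible component of the curve defined by this equality. On that component, the $w$-coordinates of the two factors are branches $f_1,f_2$ of $a_1,a_2$. If $f_1\neq f_2$, then by Lemma \ref{spec}(b) they satisfy one of the alternatives (i)--(iii) of Lemma \ref{three}. We denote by $D$ a smooth projective curve covering the component; in case (iii) we choose it so that $\xi_1,\xi_2$ are rational on $D$. All this applies equally to any two neighboring mirrors, and with $z$ and $w$ exchanged.

In every case $f_1$ and $f_2$ have the same poles on $D$. In case (iii) these are the zeros and poles of $\xi_1$. So $w(P)=\infty$ if and only if $w(Q)=\infty$. Hence, over any given value of $z$, either all points of the five curves are poles of $w$, or none is. The same holds with the coordinates exchanged. Thus there are non-empty finite sets $Z,Y\subset C\cup\{\infty\}$ such that
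\begin{equation}\label{poles}
w^{-1}(\infty)=z^{-1}(Z),\qquad z^{-1}(\infty)=w^{-1}(Y)\qquad\text{on every }\hat a_j.
\end{equation}

\medskip
{\bf Case A:} $\infty\in Z$. Then $Y=\{\infty\}$, so $z$ and $w$ have the same poles on each mirror. Only alternative (i) can occur, for either order of the coordinates. Hence the ratio $\operatorname{ord}w/\operatorname{ord}z$ is the same at any pole on $\hat a_j$ and any pole on $\hat a_{j+1}$. So it has a single value $\alpha$ at all poles of all mirrors. Exchanging the coordinates if necessary, assume $\alpha\leq1$.

With $z$ and $w$ exchanged, alternative (i) would require $1/\alpha<1$. So neighboring mirrors have no pair of distinct branches $z(w)$. Therefore all five mirrors are the same curve $z=R(w)$, with $R$ rational. By \eqref{poles}, $R$ is a polynomial; let $\kappa w^n$ be its leading term. We have $n\geq2$, since otherwise $p_1=m_1$.

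This curve has two distinct branches $w(z)$. They give a degenerate pentagon of type (i), with $\alpha=1/n$. By Lemma \ref{one},
$$\frac{R(w_4)-R(w_3)}{w_4-w_3}=\frac1{p_3}\sim n^2\kappa\,w_3^{n-1}.$$
So $w_4/w_3$ has a finite limit $\theta$, and $\Phi(\theta)=n^2$, where $\Phi(t)=1+t+\dots+t^{n-1}$. In the same way $w_4/w_5\to\tilde\theta$ with $\Phi(\tilde\theta)=n^2$. The reflection law at $A_4$ reads $1/(p_3p_4)=R'(w_4)^2$, and its leading terms give
$$\Phi(1/\theta)\,\Phi(1/\tilde\theta)=n^2.$$
The numbers $\theta,\tilde\theta$ are algebraic, hence complex. They lie outside the closed unit disk, because $|\Phi|\leq n$ on that disk. So both factors on the left have modulus less than $n$, a contradiction.

\medskip
{\bf Case B:} $\infty\notin Z$. Then $z$ and $w$ have no common pole, $Y\subset C$, and alternative (i) cannot occur. By \eqref{poles}, on each curve $D$ we have
\begin{equation}\label{Y}
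x^{-1}(\infty)=f_1^{-1}(Y)=f_2^{-1}(Y).
\end{equation}
The constant $c$ in (ii) or (iii) belongs to $Y$. In each of the next two claims we translate $w$ so that $c=0$. Let $\rho_j$ be the ratio $\deg w/\deg z$ on $\hat a_j$.

\medskip
{\bf Claim 1.} {\it Alternative (iii) cannot occur.}

Write $1+1/b=n/l$ in lowest terms, so that $n>l\geq1$, and put $J(\xi)=(1-\xi)^n/\xi^l$. Then $f_i^l=\kappa_iJ(\xi_i)$ with $\kappa_i\in C^*$. The curve $\{f^l=\kappa_iJ(\xi)\}$ is irreducible, because $J$ has a zero of order prime to $l$. So $(f_i,\xi_i)$ maps $D$ onto it. By \eqref{Y}, the non-empty finite set $\Sigma_i=\xi_i(x^{-1}(\infty))$ is therefore a union of whole fibers $J^{-1}(t)$ with $t\in C$.

Such a fiber is the set of roots of $(1-\xi)^n-t\xi^l$. The product of these roots, counted with multiplicity, is $1$. For $t=0$ the only root is $1$. For $t\neq0$ the only possible multiple root is $-b$, which is then exactly double, since $-b$ is the only zero of $J'/J$ and is simple. Hence the product of the elements of $\Sigma_i$ is $1$, where $-b$ is counted twice if present.

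The map $\xi\mapsto b^2/\xi$ takes $\Sigma_1$ onto $\Sigma_2$ and fixes $-b$. Multiplying the two products, we find that a positive power of $b$ equals $1$. This contradicts $0<b<1$ and proves the claim.

\medskip
{\bf Claim 2.} {\it If alternative (ii) occurs, then $Y=\{c\}$ and $\sigma=\rho_2/\rho_1$.}

Write $\sigma=n/l$ in lowest terms. Then $f_1=t^l$ and $f_2=\kappa t^n$ for some $\kappa\in C^*$ and some non-constant rational function $t$ on $D$. By \eqref{Y}, the conditions $t^l\in Y$ and $\kappa t^n\in Y$ define the same subset of $C^*$. Counting it gives $l\,|Y\setminus\{0\}|=n\,|Y\setminus\{0\}|$. As $n\neq l$, we get $Y=\{0\}$. Finally, $\rho_i=\deg f_i/\deg x$ on $D$, which gives the formula for $\sigma$ and proves the claim.

\medskip
Suppose that no two neighboring mirrors have a pair of distinct branches, for either order of the coordinates. Then all the mirrors are one curve, on which $z$ and $w$ have degree one and different poles. This curve is a circle, which contradicts Proposition \ref{algpol}.

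So, after exchanging the coordinates if necessary, alternative (ii) occurs for some pair of neighbors. By Claim 2, the $\rho_j$ are not all equal, and we may assume $Y=\{0\}$. At a pole $P$ of $z$ put $s(P)=-\operatorname{ord}_Pw/\operatorname{ord}_Pz$.

Suppose $a_j\neq a_{j+1}$. Any poles $P\in\hat a_j$ and $Q\in\hat a_{j+1}$ of $z$ lie on a component of type (ii), so $s(Q)/s(P)=\rho_{j+1}/\rho_j$. Hence $s$ takes a single value on each of these two mirrors. The mirrors are not all equal, so each of them coincides with a mirror that has a different neighbor. Thus $s$ takes a single value on every $\hat a_j$. This value is $\rho_j$, because the zeros of $w$ are exactly the poles of $z$.

The last assertion of (ii) now says that $\rho_2>\rho_1$ implies $\rho_5>\rho_4$. By cyclic symmetry,
$$\rho_{j+1}>\rho_j\quad\Longrightarrow\quad\rho_{j+4}>\rho_{j+3}.$$
The first inequality holds for some $j$, since the $\rho_j$ are not all equal. As $3$ generates $\mathbb Z/5$, it then holds for every $j$, which is impossible around a cycle. This proves Proposition \ref{nopent}, and with it Theorems \ref{five} and \ref{realfive}.
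\end{proof}

\end{document}
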